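\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\snr}{\mathsf{snr}}
\newcommand{\mmse}{\mathsf{mmse}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{The Polynomial-Time Sampling Rate-Distortion Tradeoff\\ in Compressed Sensing}
\author{Claude}
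\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
When a vector with i.i.d.\ entries is estimated from a proportional number of noisy Gaussian measurements, the best known efficient algorithm, approximate message passing (AMP), can fall far short of the optimal estimator. It has been conjectured that no efficient algorithm does better. In this paper, the conjecture is derived from the hardness of a single problem: finding a noisy sparse vector, with one nonzero entry per block, that is planted in a random subspace of nearly linear dimension. This assumption involves no sharp constant and lies a polynomial factor inside the regime that is believed to be hard. The conclusion is sharp. For every signal distribution of finite variance, every finite signal-to-noise ratio, and all but countably many sampling rates, no polynomial-time algorithm improves on the risk of AMP by any constant. Under the same assumption, the polynomial-time sampling rate-distortion function for sparsity pattern recovery is determined exactly. The proof is a polynomial-time reduction that runs AMP backwards from its fixed point.
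\end{abstract}

\section{Introduction}

\IEEEPARstart{C}{onsider} the task of estimating a vector $X$ of length $n$, or the locations of its nonzero entries, from the $m$ samples
\begin{align}\label{eq:model}
Y = AX+\sigma W,
\end{align}
where $A$ is a known Gaussian matrix and $W$ is white Gaussian noise. Reeves and Gastpar \cite{RG} studied this task when the sparsity rate $\kappa$, the sampling rate $\rho=m/n$ and the signal-to-noise ratio (SNR) are constants. They bounded the sampling rate that exhaustive search needs to attain a given fraction of detection errors, and computed the corresponding rate for several efficient algorithms. The best of these is approximate message passing (AMP) \cite{DMM,BM} with the posterior-mean denoiser. At high SNR the two answers differ substantially: exhaustive search succeeds at any rate above $\kappa$, whereas AMP needs a rate of order $\kappa\log(1/\kappa)$.

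The information-theoretic side of this comparison has since been settled by proofs of the replica formula \cite{RP,BMDK,BKMMZ}. The computational side has remained open. The region between the two thresholds is known as the {\em hard phase}, and it has been conjectured that AMP is optimal there among all polynomial-time algorithms (see \cite{KMSSZ} and \cite[Conjecture~1.1]{CM}). This paper reduces the conjecture to a qualitative assumption about a different problem.

\subsection{Overview of Main Contributions}

The assumption concerns a block version of the {\em planted sparse vector} problem, which is defined in Section~\ref{sec:hyp}. The main contributions are as follows.
\begin{enumerate}
\item {\em Reduction:} Any algorithm that improves on AMP by a constant yields an algorithm for the planted sparse vector problem with polynomial overhead (Theorem~\ref{thm:main}). It is enough that the improvement occurs for one signal distribution, one SNR and one sampling rate, with probability bounded away from zero. This statement is unconditional.

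\item {\em Computational Limits:} If the planted sparse vector problem is hard, then the polynomial-time mean-squared error and the polynomial-time sampling rate-distortion function are those of AMP (Corollary~\ref{cor:mse} and Theorem~\ref{thm:rd}). In particular, the high-SNR gap observed in \cite{RG} cannot be narrowed by a better decoder.

\item {\em Sharp Thresholds from a Coarse Assumption:} The assumption does not mention the signal distribution, the SNR, the sampling rate or any threshold. The state evolution recursion and its stability condition both arise from the reduction itself.
\end{enumerate}

The lower bounds in the second item are conditional, as are all known lower bounds of this kind against general polynomial-time algorithms.

\subsection{Relation to Previous Work}

In the model \eqref{eq:model}, AMP is known to be optimal within certain restricted classes, namely convex penalized estimators \cite{CM} and first-order methods with a bounded number of iterations \cite{CMW}. These are the closest earlier results. For sublinear sparsity, evidence of a computational gap comes from the overlap gap property \cite{GZ} and from low-degree bounds for detection \cite{FP}. In the spiked Wigner model, AMP is optimal among polynomials of constant degree \cite{MW}, and this was recently extended to polynomial degree \cite{Li} and to degree $o(n)$ \cite{FJSW}. None of these results applies to general algorithms.

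Reductions have been used to show that sparse regression is hard for correlated or ill-conditioned matrices, starting from sparse principal component analysis \cite{BDT,KKMR} or from lattice problems \cite{GVV}. The last reference also treats essentially isotropic matrices, in a regime where the signal is not identifiable. To our knowledge, no previously published reduction applies to the hard phase at linear sparsity.

The planted sparse vector problem is studied in \cite{DH,HSSS,MaoWein}. Its link with negatively spiked Wishart matrices, which are an intermediate step here, goes back to Bandeira, Kunisky and Wein \cite{BKW}. The use of a partite planted problem, and of linear maps on its blocks to produce a prescribed signal, is modeled on the work of Brennan and Bresler \cite{BB}. Our backward recursion reverses the Gaussian conditioning argument of Bolthausen \cite{Bolt} and of Bayati and Montanari \cite{BM}.

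\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm and the operator norm, and $\|\cdot\|_F$ for the Frobenius norm. A {\em standard} vector or matrix has i.i.d.\ $\cN(0,1)$ entries. The notation $Z_n=O_P(a_n)$ means that $Z_n/a_n$ is tight, and ``with high probability'' means with probability $1-o(1)$. Positive constants $c$ and $C$ may depend on the fixed parameters but not on $n$. Logarithms are natural.

\section{Problem Formulation}

\subsection{Signal and Measurement Models}

In \eqref{eq:model}, the entries of $X$ are i.i.d.\ from a known distribution $p_X$ with finite variance, the entries of $A\in\bR^{m\times n}$ are i.i.d.\ $\cN(0,1/n)$, and $W$ is standard. These objects are independent. The noise power $\sigma^2=1/\snr$ is positive, and $m/n\to\rho\in(0,\infty)$.

The {\em scalar model} at level $\gamma>0$ is the observation of $X_1+\gamma^{-1/2}W_1$. Its minimum mean-squared error is denoted by $\mmse(\gamma)$.

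\subsection{Distortion Measures}

A {\em loss} is a measurable function $\ell:\bR\times\mathcal{A}\to[0,1]$, where $\mathcal{A}$ is a finite set of actions. An algorithm receives $(Y,A)$ and returns $\hat a\in\mathcal{A}^n$. We write $\sR(\gamma)$ for the Bayes risk of the scalar model under $\ell$. This function is continuous and non-increasing.

For sparsity pattern recovery we use the measure of \cite{RG}. Let $\kappa=\Pr[X_1\neq0]\in(0,1)$, let $S^*$ be the support of $X$, and let $\hat S$ be an estimate of size $\lceil\kappa n\rceil$. Then
\begin{align*}
d(S^*,\hat S)=\max\big(|S^*\setminus\hat S|/|S^*|,\ |\hat S\setminus S^*|/|\hat S|\big).
\end{align*}

\begin{definition}
The {\em polynomial-time sampling rate-distortion function} $\rho^{(\text{poly})}(D)$ is the infimum of the rates $\rho$ at which some randomized polynomial-time algorithm satisfies $\Pr[d(S^*,\hat S)>D]\to0$.
\end{definition}

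The signals in \cite{RG} are deterministic sequences with limiting empirical distribution $p_X$. An i.i.d.\ sequence is almost surely of this kind, so our lower bounds apply to that formulation as well.

\subsection{Computational Model and Hardness Assumption}\label{sec:hyp}

As is customary for reductions between Gaussian problems, we use real arithmetic, in which Gaussian sampling and matrix factorizations are exact and take polynomial time. One-dimensional operations involving the fixed pair $(p_X,\ell)$, such as computing or sampling a scalar posterior, have unit cost.

\begin{definition}\label{def:psv}
Let $B=\lceil\log n\rceil^3$, $K=\lfloor n/B^4\rfloor$ and $P=I_B-\one\one^T/B$, and fix a noise level $\nu\in(0,1/2]$. Draw $\theta$ uniformly from the unit sphere of $\bR^K$. Independently for $i\in[2n]$, draw $J_i$ uniformly from $[B]$, draw standard $\xi_i\in\bR^B$ and $\Xi_i\in\bR^{B\times K}$, and set
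\begin{align}\label{eq:psv}
G_i=\big(\sqrt{1-\nu^2}\,s_i+\nu P\xi_i\big)\theta^T+P\,\Xi_i(I-\theta\theta^T),
\qquad s_i=\sqrt B\,P\mathbf{e}_{J_i},
\end{align}
where $\mathbf e_j$ is the $j$th coordinate vector. The problem $\mathrm{PSV}(n,\nu)$ is to recover the indices $J_i$ from $G_1,\dots,G_{2n}$.
\end{definition}

Stacking the blocks gives a $2nB\times K$ matrix $G$. Its columns span a random subspace that contains a centered and noisy copy of a vector with one nonzero entry per block.

\begin{hypothesis}\label{hyp}
For every fixed $\nu$, the probability that a given randomized polynomial-time algorithm recovers half of the indices in $\mathrm{PSV}(n,\nu)$ tends to zero.
\end{hypothesis}

For sparse vectors with i.i.d.\ entries and density $1/B$, Mao and Wein \cite{MaoWein} conjecture hardness as soon as $K$ exceeds $\sqrt n$ by polylogarithmic factors. Hypothesis~\ref{hyp} is the block analogue of their conjecture, restricted to $K=n^{1-o(1)}$. We do not claim that the two versions are equivalent. Direct evidence for the block version is given in Section~\ref{sec:evidence}.

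\section{Computational Sampling Rate-Distortion Bounds}

\subsection{Optimality of Approximate Message Passing}

Define
\begin{align}\label{eq:gstar}
\varphi(\gamma)=\gamma\big(\sigma^2+\mmse(\gamma)\big),\qquad
\gamma_*=\inf\{\gamma>0:\varphi(\gamma)>\rho\}.
\end{align}
By state evolution \cite{BM}, a bounded number of AMP iterations produces a vector that behaves like the scalar model at a level arbitrarily close to the smallest solution of $\varphi(\gamma)=\rho$. (If the posterior mean is not Lipschitz, one uses Lipschitz approximations of it.) This smallest solution is non-decreasing in $\rho$, and $\gamma_*$ is its right limit. The two therefore agree except at the countably many rates where the performance of AMP jumps. At all other rates, AMP approaches the risk $\sR(\gamma_*)$.

Our main result is the converse. The proof is given in Appendix~\ref{app:main}.

\begin{theorem}\label{thm:main}
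Fix $(p_X,\snr,\rho,\ell)$ and $\epsilon>0$. Suppose that an algorithm with running time $\mathcal{T}(n)$ satisfies
\begin{align}\label{eq:success}
\limsup_{n\to\infty}\ \Pr\Big[\frac1n\sum_{i=1}^n\ell(X_i,\hat a_i)\le\sR(\gamma_*)-\epsilon\Big]>0 .
\end{align}
Then, for every sufficiently small constant $\nu>0$, there is an algorithm with running time $n^{O(1)}\mathcal{T}(n)$ that recovers all but $o(n)$ of the indices in $\mathrm{PSV}(n,\nu)$, with probability bounded away from zero for infinitely many $n$.
\end{theorem}

Since the overhead is polynomial, stronger assumptions give stronger conclusions. If the planted sparse vector problem requires time $\exp(n^{1-o(1)})$, then so does any improvement on AMP.

\begin{cor}\label{cor:mse}
Under Hypothesis~\ref{hyp}, every polynomial-time estimator $\hat X$ satisfies, for every $\epsilon>0$,
\begin{align*}
\Pr\big[\|\hat X-X\|^2/n\le\mmse(\gamma_*)-\epsilon\big]\to0 .
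\end{align*}
\end{cor}
\begin{proof}
Clipping $X_i$ and $\hat X_i$ to $[-L,L]$ does not increase the squared error. Rounding the clipped estimate to a fine grid increases it by an arbitrarily small amount. After scaling, the result is a loss to which Theorem~\ref{thm:main} applies. The scalar minimum mean-squared error of the clipped variable tends to $\mmse(\gamma_*)$ as $L\to\infty$.
\end{proof}

\subsection{Sparsity Pattern Recovery}

In the scalar model, let
\begin{align*}
\sD(\gamma)=\frac1\kappa\min_{\phi}\ \max\big(\Pr[X_1\ne0,\phi=0],\ \Pr[X_1=0,\phi=1]\big),
\end{align*}
where $\phi$ ranges over randomized tests. The likelihood ratio is analytic and non-constant, so by the Neyman-Pearson lemma the optimal test is deterministic and essentially unique. A test based on a noisier observation is strictly randomized, and hence strictly worse. Thus $\sD$ decreases strictly and continuously from $1-\kappa$ to $0$, and we write $\gamma_D$ for the solution of $\sD(\gamma)=D$.

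\begin{theorem}\label{thm:rd}
Under Hypothesis~\ref{hyp}, for every $D\in(0,1-\kappa)$,
\begin{align}\label{eq:rd}
\rho^{(\text{poly})}(D)=\max_{0<\gamma\le\gamma_D}\ \gamma\Big(\frac1{\snr}+\mmse(\gamma)\Big).
\end{align}
Moreover, at any smaller rate every polynomial-time algorithm satisfies $\Pr[d(S^*,\hat S)\le D]\to0$.
\end{theorem}
\begin{proof}
If $\rho$ exceeds the right-hand side of \eqref{eq:rd}, then AMP reaches a level above $\gamma_D$ in finitely many iterations. Selecting the $\lceil\kappa n\rceil$ coordinates with the largest likelihood ratios then attains the distortion $D$, as in \cite{RG}.

If $\rho$ is smaller, then $\gamma_*<\gamma_D$ and so $\sD(\gamma_*)>D$. By the minimax theorem there is a convex combination $\ell$ of the indicators of a missed detection and of a false alarm for which $\sR(\gamma_*)=\kappa\sD(\gamma_*)$. Since $|S^*|/n\to\kappa$, an estimate with $d(S^*,\hat S)\le D$ has average loss at most $\kappa D+o(1)$. Theorem~\ref{thm:main} completes the proof.
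\end{proof}

When $p_X$ is symmetric, the likelihood ratio increases with the magnitude of the observation. The right-hand side of \eqref{eq:rd} is then exactly the function $\rho^{(\text{AMP-MMSE})}$ of \cite{RG}.

\section{Analysis}

\subsection{Stability Thresholds}

The stability threshold of \cite{RG} is the limit of the sampling rate-distortion function as $\snr\to\infty$ and then $D\to0$. For exhaustive search it equals $\kappa$. Under Hypothesis~\ref{hyp}, Theorem~\ref{thm:rd} gives
\begin{align*}
\varrho^{(\text{poly})}=\sup_{\gamma>0}\ \gamma\,\mmse(\gamma).
\end{align*}
The following standard calculation shows that the ratio of the two thresholds is unbounded.

\begin{prop}
Let the nonzero part of $p_X$ be the law of $U/\sqrt\kappa$, for a fixed nonzero random variable $U$ with $\bE[U^2]=1$. Then
\begin{align*}
\liminf_{\kappa\to0}\ \frac{\sup_\gamma\gamma\,\mmse(\gamma)}{2\kappa\log(1/\kappa)}\ \ge\ \sup_{t>0}\frac{\bE[U^2\one(|U|<t)]}{t^2}.
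\end{align*}
The right-hand side is positive, and it equals one if $|U|=1$.
\end{prop}
\begin{proof}
Take $\gamma=2\kappa\log(1/\kappa)/t^2$ and $z=\sqrt\gamma X_1+W_1$. Since $e^{\mu z-\mu^2/2}\le e^{z^2/2}$ for all $\mu$, we have $\sqrt\kappa\,|\bE[X_1|z]|\le\kappa e^{z^2/2}/(1-\kappa)$. Given $X_1\neq0$ and $|U|<t$, this bound tends to zero. Fatou's lemma gives $\liminf\mmse(\gamma)\ge\bE[U^2\one(|U|<t)]$.
\end{proof}

\subsection{Evidence for the Hypothesis}\label{sec:evidence}

The blocks \eqref{eq:psv} have the same mean and covariance as the null blocks $P\,\Xi_i$. The next result, proved in Appendix~\ref{app:ld}, shows that polynomials of nearly linear degree cannot tell the two models apart.

\begin{prop}\label{prop:ld}
Let $\bE_0$ and $\mathrm{Var}_0$ refer to the null model. Uniformly over polynomials $f$ in the entries of $G$ with degree at most $d_n=o(n/B^{18})$,
\begin{align*}
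|\bE f-\bE_0f|=o(1)\sqrt{\mathrm{Var}_0f}.
\end{align*}
\end{prop}

The same proof excludes logarithmic degree whenever $K\ge n^{2/3+c}$, so Hypothesis~\ref{hyp} has polynomial slack. Lattice methods solve noiseless problems of this type \cite{ZSWB}, which is why $\nu$ is a positive constant.

\subsection{Structure of the Reduction}

At a fixed point of AMP, the error $v$ has centered and nearly independent coordinates given the current estimate. The unexplored part of the matrix carries only the information that its rows are nearly orthogonal to $v$. The reduction builds this state first and then works backwards.
\begin{enumerate}
\item It samples the scalar observations that AMP would have reached. For each coordinate it prepares a list of $B$ possible errors that sum to zero. The hidden index $J_i$ selects the true error.
\item From the $K$-dimensional planted subspace it constructs a linear number of rows that are nearly orthogonal to $v$ and otherwise isotropic. The coordinates of $v$ have unequal variances, and the construction succeeds because the fixed point is stable.
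\item It restores one row for each of $O(\log n)$ AMP iterations, in reverse order.
\item The result is within squared distance $O(\log n)$ of a true instance. A small amount of fresh noise hides the difference, at a polynomial cost in the probability of success.
\end{enumerate}
An algorithm that beats AMP must favor the true entries of the lists, and this reveals the planted vector.

\section{Discussion}

\subsection{Near-Optimality of Efficient Algorithms}

The bounds of \cite{RG} left two possible explanations for the gap at high SNR: the decoders might be inadequate, or the problem might be hard. Under Hypothesis~\ref{hyp} the second explanation is correct, and it accounts for the entire gap. With i.i.d.\ Gaussian matrices, the global minimizer of the replica potential describes the best estimator, and the first stable fixed point describes the best efficient one.

\subsection{Role of Model Assumptions}

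The distribution of the matrix matters. Spatial coupling \cite{KMSSZ,DJM} and the rate-sharing construction of \cite{RG} can give efficient recovery at rates below \eqref{eq:rd}. Our result indicates that such gains can only come from the design of the measurements. Noise also matters, since lattice methods recover discrete signals from very few noiseless samples \cite{GZlll}.

We have not derived Hypothesis~\ref{hyp} from the planted clique conjecture or from a worst-case assumption. By Theorem~\ref{thm:main}, such a derivation would apply at once to every instance of the model \eqref{eq:model}.

\appendices

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

Throughout the appendices, measurement matrices are scaled to be standard, so that the samples are $Ax/\sqrt n+\sigma W$. We fix $p_0>0$ and restrict attention to an infinite set of $n$ on which the probability in \eqref{eq:success} is at least $p_0$. Couplings are constructed on extensions of the probability space.

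\subsection{Choice of Parameters}\label{app:par}

Choose $\gamma_+>\gamma_*$ with $\varphi(\gamma_+)>\rho$ and $\sR(\gamma_+)\ge\sR(\gamma_*)-\epsilon/8$. Then choose $0<\sigma_0<\sigma_1<\sigma$ with $\gamma_+(\sigma_0^2+\mmse(\gamma_+))>\rho$.

We modify the scalar model by smoothing the signal and revealing its large values. For $X\sim p_X$, an independent standard variable $N$, and an independent Brownian motion $\mathsf{B}$, let
\begin{align*}
\tilde X=X+\sqrt\tau N,\qquad S=X\one(|X|>L),\qquad Z(\gamma)=\gamma\tilde X+\mathsf{B}(\gamma).
\end{align*}
Let $M(\gamma)$ and $V(\gamma)$ be the conditional mean and variance of $\tilde X$ given $S$ and the path of $Z$ up to time $\gamma$, and let $e(\gamma)=\bE V(\gamma)$. Under this conditioning, $\tilde X$ equals $(X+\tau Z(\gamma))/(1+\tau\gamma)$ plus an independent $\cN(0,\tau/(1+\tau\gamma))$ variable, and $X$ is either known or bounded by $L$. Hence, uniformly over $\gamma\le\gamma_+$ and over the observations,
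\begin{align}\label{eq:regular}
\tilde X-M(\gamma)\text{ is conditionally sub-Gaussian and has density at least $c$ on }[-2,2].
\end{align}
We also use two standard identities \cite{LS,GWSV}. First, $dM=V\,d\hat{\mathsf B}$ for a Brownian motion $\hat{\mathsf B}$. Second, $e$ is continuously differentiable with $e'=-\bE V^2$.

As an observation of $X$, the variable $Z(\gamma)$ is noisier than the scalar model at level $\gamma$. Therefore
\begin{align*}
e(\gamma)\ge(1+\tau\gamma)^{-2}\inf_f\bE\big[(X-f(X+\gamma^{-1/2}W_1))^2\one(|X|\le L)\big],
\end{align*}
and the infimum increases to $\mmse(\gamma)$ as $L\to\infty$. We can thus fix $L$ large and $\tau$ small so that
\begin{align}\label{eq:tauL}
\gamma_+(\sigma_0^2+e(\gamma_+))>\rho,\qquad\Pr[|X|>L]\le\epsilon/8,\qquad\tau(1+\sqrt\rho)^2<\sigma^2-\sigma_1^2 .
\end{align}

By Sard's theorem, the function $\gamma\mapsto\gamma(\sigma_0^2+e(\gamma))$ has a regular value $\rho_0$ strictly between $\rho$ and its value at $\gamma_+$. Let $m_0=\lceil\rho_0n\rceil$ and define
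\begin{align}\label{eq:se}
\gamma_0=0,\qquad e_t=e(\gamma_t),\qquad\gamma_{t+1}=\frac{\rho_0}{\sigma_0^2+e_t}.
\end{align}
This sequence increases strictly to the first point $\gamma_\infty<\gamma_+$ at which the function equals $\rho_0$. The derivative there is nonnegative and nonzero, which gives the stability condition
\begin{align}\label{eq:stable}
\gamma_\infty^2\,\bE V(\gamma_\infty)^2<\rho_0 .
\end{align}
Equivalently, the map in \eqref{eq:se} has slope less than one at $\gamma_\infty$. The convergence is therefore geometric. With $e_\infty=e(\gamma_\infty)$, we fix $T=O(\log n)$ such that $e_T-e_\infty\le1/n$.

Finally, revealing $S$ lowers a Bayes risk by at most $\Pr[|X|>L]$. Hence
\begin{align}\label{eq:risk}
\bE\min_{a}\bE[\ell(X,a)\,|\,S,Z(\gamma_\infty)]\ge\sR(\gamma_*)-\epsilon/4 .
\end{align}

\subsection{Encoding the Signal}

The reduction first samples $n$ independent copies of $(S,Z(\gamma_1),\dots,Z(\gamma_{T+1}),Z(\gamma_\infty))$. Call this collection $\cZ$. It determines the vectors $M_t\in\bR^n$ of conditional means at the times $\gamma_t$, and the conditional variances $V_i$ at time $\gamma_\infty$. The {\em posterior} of coordinate $i$ is the law of $(X,\tilde X-M(\gamma_\infty))$ given its part of $\cZ$.

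The next lemma is a constructive form of complete mixability \cite{WW}.

\begin{lemma}\label{lem:list}
Given $\cZ$, one can sample in polynomial time independent lists $(x_{ij},c_{ij})_{j\in[B]}$, $i\in[n]$, with the following properties.
\begin{enumerate}[(a)]
\item $\sum_jc_{ij}=0$ for every $i$.
\item The law of a uniformly chosen entry of list $i$ is within total variation $n^{-\omega(1)}$ of the posterior.
\item With high probability, uniformly in $i$ and $a$, the list averages of $c_{ij}^2$ and of $\ell(x_{ij},a)$ are within $o(1)$ of their posterior expectations. Also $\sum_{i,j}c_{ij}^4=O_P(nB)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$ and let $q$ be the posterior law of the second component. Put $r=\lceil\sqrt B\log n\rceil$ and $\delta=4r/B=o(1)$. By \eqref{eq:regular} we can write $q=(1-\delta)q'+\delta\,\mathrm{Unif}[-2,2]$, where $q'$ is centered and uniformly sub-Gaussian. Draw $B-4r$ independent values from $q'$ and denote their sum by $-rt$. The remaining entries will be $r$ copies of a quadruple whose sum is $t$ and whose average marginal law is $\mathrm{Unif}[-2,2]$.

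We use the classical decomposition of a centered law into two-point laws. Draw $t'$ from the law of $t$, restricted to the sign opposite to that of $t$ and reweighted by absolute value. Let $U$ be uniform on the interval with center $t/2$ and length $|t'|$. Since $\bE t=0$, given that $\{t,t'\}=\{-a,b\}$ with $a,b>0$, we have $t=b$ with probability $a/(a+b)$. The two possible intervals for $U$ partition $[-\frac{a+b}2,\frac{a+b}2]$, and they are chosen in proportion to their lengths. Hence $U$ is symmetric. Also, $t-U$ has the same law as $U$.

We have $\Pr[|t|>z]\le2e^{-cz^2\log^2n}$ and $\bE|t|\ge c/\log n$. Thus $t'$ can be drawn by rejection with error $n^{-\omega(1)}$, and $|U|\le1$ except with probability $n^{-\omega(1)}$.

Let $U^*$ be an independent copy of $U$. Draw $R$ uniformly from $[-1,1]$ and $R'$ uniformly from $[-2,2]\setminus[U^*-1,U^*+1]$. The quadruple is
\begin{align*}
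(U+R,\ t-U-R,\ R',\ -R').
\end{align*}
Its first two entries have the law of $U+R$, and its last two have the law of $R'$. The equal mixture of these laws is $\mathrm{Unif}[-2,2]$, up to the probability that $|U|>1$. This defines the $c_{ij}$. Draw each $x_{ij}$ independently from the law of $X$ given $S=S_i$ and $\tilde X=M_{\infty,i}+c_{ij}$. Parts (a) and (b) follow.

For (c), the first $B-4r$ entries are i.i.d., their relevant expectations are within $O(\delta)$ of those of the posterior, and the other $o(B)$ values $c_{ij}$ are bounded with high probability. Since $B/\log n\to\infty$, Bernstein's inequality and a union bound give the first claim. The second follows from Markov's inequality.
\end{proof}

Let $c_i=(c_{ij})_j$ and $d_i=\|c_i\|/\sqrt B$. Using the hidden indices of the first $n$ blocks, define
\begin{align*}
x_i=x_{iJ_i},\qquad v_i=c_{iJ_i},\qquad u_i=v_i/d_i,\qquad\tilde x=M_\infty+v .
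\end{align*}
By Lemma~\ref{lem:list}(b), the triple $(x,\tilde x,\cZ)$ is within total variation $o(1)$ of $n$ independent copies of the model of Section~\ref{app:par}. We treat it as having exactly that law, which changes all probabilities by $o(1)$. Let $\cH$ be the $\sigma$-field generated by $\cZ$, the lists, the indices $J_1,\dots,J_n$ and $\theta$.

The reduction forms the $n\times K$ matrix $\Gamma$ with rows $c_i^TG_i/\|c_i\|$. Since $Pc_i=c_i$,
\begin{align}\label{eq:Gamma}
\Gamma=g\theta^T+\Xi(I-\theta\theta^T),\qquad g=\sqrt{1-\nu^2}\,u+\nu\xi,
\end{align}
where $\xi\in\bR^n$ and $\Xi\in\bR^{n\times K}$ are standard and independent of each other and of $\cH$.

\subsection{Simulating the Measurements}

For $z\in\bR^n$, let
\begin{align*}
q(z)=\frac{\|z\|^2}n+\sigma_0^2,\qquad\sC(z)=I-\frac{zz^T}{nq(z)},
\end{align*}
and let $\sH_r(z)$ be the law of a matrix with $r$ independent $\cN(0,\sC(z))$ rows. This is the law of a standard matrix conditioned on the event that its noisy measurements of $z$ are all zero. The next two results are proved in Appendices~\ref{app:hom} and \ref{app:back}.

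\begin{prop}\label{prop:hom}
For every sufficiently small $\nu>0$, one can compute in polynomial time, from $\cZ$, the lists and $\Gamma$, a matrix $\hat H$ with the following property. There is a matrix $H$ with conditional law $\sH_{m_0}(v)$ given $\cH$ such that $\|\hat H-H\|_F^2=O_P(\log n)$.
\end{prop}

\begin{prop}\label{prop:back}
Let $z_0=\tilde x-M_0$. One can compute in polynomial time, from $\cZ$ and $\hat H$, a pair $(\hat y,\hat A)$ with $m_0$ rows and the following property. There are standard $A_0$ and $W_0$, independent of each other and of $(x,\tilde x)$, such that $y_0=A_0z_0/\sqrt n+\sigma_0W_0$ satisfies
\begin{align}\label{eq:close}
\|\hat y-y_0\|^2+\|\hat A-A_0\|_F^2=O_P(\log n).
\end{align}
\end{prop}

\subsection{Removing the Simulation Error}

Choose $\eta\in(0,1)$ with $(\sigma_0^2+\eta e_0)/(1-\eta)+\eta=\sigma_1^2$. In the definition of $y_0$, replace $\sigma_0^2$ by $\sigma_0^2+\eta(e_0-\|z_0\|^2/n)$, which is positive with high probability. This moves $y_0$ by $O_P(1)$, so \eqref{eq:close} still holds.

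A {\em trial} on a pair $(y,A)$ consists of the following steps.
\begin{enumerate}
\item With fresh standard $N$ and $N'$, set $A_1=\sqrt{1-\eta}\,A+\sqrt\eta\,N$ and $y_1=y/\sqrt{1-\eta}+\sqrt\eta\,N'$.
\item Keep the first $m$ rows. Add to $y_1$ the vector $A_1M_0/\sqrt n$ and fresh Gaussian noise with covariance $(\sigma^2-\sigma_1^2)I-\tau A_1A_1^T/n$. Abort if this matrix is not positive semidefinite.
\item Run the given algorithm on the resulting samples and the matrix $A_1/\sqrt n$.
\end{enumerate}
The trial {\em succeeds} if the average loss with respect to $x$ is at most $\sR(\gamma_*)-\epsilon$.

Consider a trial on $(y_0,A_0)$. We can write $A_0=\sqrt{1-\eta}\,A_1+\sqrt\eta\,N''$ with $N''$ standard and independent of $A_1$. By the choice of $\eta$, the first step gives $y_1=A_1z_0/\sqrt n+\sigma_1W'$, where $W'$ is standard and independent of $(x,\tilde x,A_1)$. The second step replaces $z_0$ by $\tilde x$. Given $(x,A_1)$, the vector $A_1(\tilde x-x)/\sqrt n$ is Gaussian with covariance $\tau A_1A_1^T/n$, so the total noise is white with variance $\sigma^2$. By \eqref{eq:tauL}, an abort has probability $o(1)$. The trial therefore succeeds with probability at least $p_0-o(1)$.

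Let $p(y,A)$ be the success probability of a trial on a fixed pair $(y,A)$, given $(x,M_0)$. For large $n$, we have $p(y_0,A_0)\ge p_0/4$ with probability at least $p_0/2$. For a suitable $C$, the left-hand side of \eqref{eq:close} is at most $C\log n$ with probability at least $1-p_0/4$. Suppose that both events occur. The outputs of the first step on the two pairs are Gaussian with covariance $\eta I$, so their likelihood ratio has second moment at most $n^{C'}$, where $C'=C/(\eta(1-\eta))$. The Cauchy-Schwarz inequality gives
\begin{align*}
p(\hat y,\hat A)\ge p(y_0,A_0)^2\,n^{-C'}\ge(p_0/4)^2\,n^{-C'}.
\end{align*}
The reduction performs $\lceil n^{C'+1}\rceil$ independent trials on $(\hat y,\hat A)$. With probability at least $p_0/4-o(1)$, one of them succeeds.

\subsection{Recovering the Planted Vector}

Assume that $\nu\le\epsilon/8$. For each trial, form $f_i=(\ell(x_{ij},\hat a_i))_j\in[0,1]^B$ and $b=-\sum_{i\le n}G_i^Tf_i$. Consider the first successful trial. By Lemma~\ref{lem:list}(c), \eqref{eq:risk} and the law of large numbers,
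\begin{align*}
-\sum_{i\le n}\ip{f_i}{s_i}=\sqrt B\sum_{i\le n}\Big(\frac1B\sum_jf_{ij}-f_{iJ_i}\Big)\ge\frac\epsilon2\,n\sqrt B
\end{align*}
outside an event of probability $o(1)$.

To bound $\sum_i\ip{Pf_i}{\xi_i}$, split each block noise $\xi_i$ in \eqref{eq:psv} into its component along $c_i$ and the remainder. The first components contribute at most $n\sqrt B$ with high probability. The remainders are independent of $\cH$, $\Gamma$ and the trials, so they contribute $O_P(\sqrt{nB})$. Hence $\ip b\theta\ge\epsilon n\sqrt B/4$. Since $\|G\|\le C\sqrt{nB}$ with high probability, we also have $\|b\|\le CnB$. The unit vector $\theta_1=b/\|b\|$ thus satisfies $\alpha:=\ip{\theta_1}\theta\ge c/\sqrt B$.

Next, for each trial, use fresh blocks to compute
\begin{align*}
b'=\sum_{n<i<2n}G_i^T(G_i\theta_1)^{\circ2},\qquad\theta_2=b'/\|b'\|,
\end{align*}
where the square is taken entrywise. The entries of $s_i$ are centered and the rest of $G_i$ is an independent centered Gaussian matrix. Given $(\theta,\theta_1)$, each term therefore has mean
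\begin{align*}
(1-\nu^2)^{3/2}\alpha^2\,\theta\sum_js_{ij}^3=(1-\nu^2)^{3/2}\alpha^2B^{3/2}(1-1/B)(1-2/B)\,\theta .
\end{align*}
Its second moment is at most $\bE\|G_i\|_F^2\|G_i\theta_1\|^4\le CKB^3$. For the successful trial, $b'$ consequently has a mean of length at least $cn\sqrt B$ in the direction $\theta$, and fluctuations of size $O_P(\sqrt{nKB^3})$. Thus $\|\theta_2-\theta\|=O_P(1/B)$.

The last block selects among the trials. By a union bound over polynomially many Gaussian variables, with high probability all the candidates satisfy
\begin{align*}
\max_j(G_{2n}\theta_2)_j=\sqrt{(1-\nu^2)B}\,\max(\ip{\theta_2}\theta,0)+O(\sqrt{\log n}).
\end{align*}
The candidate $\hat\theta$ with the largest value therefore has $\|\hat\theta-\theta\|=o(1)$. It follows that $\sum_i\|G_i(\hat\theta-\theta)\|^2=o(nB)$. With high probability, entry $J_i$ of every $G_i\theta$ exceeds the other entries by at least $\sqrt B/2$. Hence the largest entry of $G_i\hat\theta$ is in position $J_i$ for all but $o(n)$ blocks. This completes the proof of Theorem~\ref{thm:main}.

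\section{Proof of Proposition~\ref{prop:hom}}\label{app:hom}

Write $\gamma=\gamma_\infty$ and $\beta=\gamma/\rho_0=1/(e_\infty+\sigma_0^2)$. Cover the range of $V(\gamma)$, up to a null set, by finitely many disjoint short intervals with probabilities $\pi_k>0$. Choose $\lambda_k$ slightly above the right endpoint of the $k$th interval. By \eqref{eq:stable}, this can be done so that
\begin{align}\label{eq:bins}
\bar\sigma^2:=e_\infty+\sigma_0^2-\sum_k\pi_k\lambda_k>0,\qquad\gamma^2\sum_k\pi_k\lambda_k^2<\rho_0 .
\end{align}
{\em Class} $k$ consists of the $n_k$ coordinates whose variance $V_i$ lies in the $k$th interval. A subscript $[k]$ denotes restriction to class $k$, and $\tr_k$ is the trace over that class. A {\em class rotation} is an orthogonal matrix that acts separately on each class.

We may assume that $n_k=\pi_kn+O(\sqrt{n\log n})$. By Lemma~\ref{lem:list}(c), we may also assume that $c\le d_i^2\le\lambda_k$ on class $k$. Given the lists, the $u_i$ are independent with $\bE u_i^2=1$, so the same lemma gives
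\begin{align}\label{eq:unorm}
\|u_{[k]}\|^2=n_k+O_P(\sqrt n).
\end{align}

Let $\Lambda$ be the diagonal matrix equal to $\lambda_k$ on class $k$. Put $l_k=1/\lambda_k-\gamma$ and
\begin{align*}
Q(A)=\Lambda^{-1}-\gamma I+\frac{A^TA}{n\bar\sigma^2}.
\end{align*}
Let $\bar\sH(z)$ be defined as $\sH_{m_0}(z)$, with $\bar\sigma$ in place of $\sigma_0$. Its density with respect to the standard law is proportional to $\exp(-\|Az\|^2/(2n\bar\sigma^2))$.

\subsection{A Random Matrix Estimate}

Some of the $l_k$ may be negative. The stability condition ensures that $Q(A)$ is nevertheless positive definite.

\begin{lemma}\label{lem:rmt}
There are constants $c_1,C_1>0$ such that $\cG=\{A:c_1I\preceq Q(A)\preceq C_1I\}$ has probability at least $1-e^{-cn}$ in both of the following cases:
\begin{enumerate}[(a)]
\item $A$ is standard, with $m_0$ or $m_0-1$ rows;
\item $A\sim\bar\sH(z)$, where $\|z_{[k]}\|^2/n\to\pi_k\lambda_k$ for all $k$.
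\end{enumerate}
If $A$ is standard with $m_0$ rows, then $\tr_kQ(A)^{-1}=n_k\lambda_k+O_P(\sqrt{n\log n})$.
\end{lemma}
\begin{proof}
Let $h(y)=\sum_k\pi_k/(l_k+y)$. By \eqref{eq:bins}, $h(\gamma)=\rho_0/\gamma-\bar\sigma^2$ and $h'(\gamma)>-\rho_0/\gamma^2$. For $y_1$ slightly smaller than $\gamma$, the matrix $\Omega=\Lambda^{-1}+(y_1-\gamma)I$ is therefore positive definite, and
\begin{align}\label{eq:y1}
h(y_1)<b:=\frac{\rho_0}{y_1}-\bar\sigma^2,\qquad y_1\beta\sum_k\frac{\pi_k\lambda_k}{l_k+y_1}<1 .
\end{align}

{\em Positivity.} We use Gordon's comparison theorem in the following form \cite{TOH}. For compact index sets, continuous $\psi$, and standard $N,g_1,g_2$,
\begin{align*}
\Pr\big[\min_x\max_y\,(y^TNx+\psi)<t\big]\le2\Pr\big[\min_x\max_y\,(\|x\|g_1^Ty+\|y\|g_2^Tx+\psi)\le t\big].
\end{align*}
Write $A=N\bar\sC^{1/2}$, where $\bar\sC=I-(\beta+o(1))zz^T/n$ and $z=0$ in case (a). For a unit vector $x$, put $x'=\bar\sC^{1/2}x$ and use
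\begin{align*}
\|Nx'\|^2/(n\bar\sigma^2)\ge\max_{\|y\|\le C}\big(2y^TNx'/\sqrt n-\bar\sigma^2\|y\|^2\big).
\end{align*}
For large $C$, with exponentially high probability, the auxiliary objective is
\begin{align*}
x^T(\Lambda^{-1}-\gamma I)x+\frac{(\|g_1\|\|x'\|+g_2^Tx')_+^2}{n\bar\sigma^2}.
\end{align*}
The Cauchy-Schwarz inequality gives $(p+s)_+^2/\bar\sigma^2\ge p^2/(\bar\sigma^2+b)-s^2/b$ for $p\ge0$. Since $\|g_1\|^2/n\to\rho_0$, the objective is at least
\begin{align*}
x^T\Omega x-\frac{y_1\beta}n\ip zx^2-\frac1{nb}\ip{\bar\sC^{1/2}g_2}x^2-o(1).
\end{align*}
The vectors $\sqrt{y_1\beta/n}\,\Omega^{-1/2}z$ and $\Omega^{-1/2}\bar\sC^{1/2}g_2/\sqrt{nb}$ are asymptotically orthogonal. By \eqref{eq:y1}, their squared lengths have limits smaller than one. Fixed deviations from these limits have exponentially small probability. This proves the lower bound on $Q(A)$. The upper bound follows from $\|A\|\le C\sqrt n$.

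{\em Traces.} We use the usual resolvent argument \cite{SB}. For $\zeta\in[0,1/b]$, let $t_k=\tr_k(Q+\zeta I)^{-1}/n$, $t=\sum_kt_k$ and $y=\rho_0/(\bar\sigma^2+t)$. Let $a$ be a row of $A$ divided by $\sqrt n\,\bar\sigma$, and let $Q_a=Q-aa^T$. Then
\begin{align*}
(Q+\zeta I)^{-1}a=\frac{(Q_a+\zeta I)^{-1}a}{1+a^T(Q_a+\zeta I)^{-1}a}.
\end{align*}
By part (a) these inverses are bounded, and their class traces differ by $O(1)$. Set $\delta=\sqrt{\log n/n}$. The Hanson-Wright inequality \cite{Ver}, with a union bound over the rows and over a grid of mesh $1/n$ in $\zeta$, gives $\tr_k[(Q+\zeta I)^{-1}aa^T]=t_k/(\bar\sigma^2+t)+O(\delta)$ uniformly, with high probability. Taking the class trace of $(Q+\zeta I)^{-1}(Q+\zeta I)=I$ yields
\begin{align}\label{eq:fp}
\pi_k=(l_k+\zeta+y)\,t_k+O(\delta).
\end{align}

At $\zeta=1/b$ we have $t<b$. If $t=b$ for some $\zeta$, then $y=y_1$ and \eqref{eq:fp} gives $b=h(y_1+\zeta)+o(1)$, which contradicts \eqref{eq:y1}. By continuity, $t<b$ and $y>y_1$ at $\zeta=0$. There, \eqref{eq:fp} gives $\Psi(y)=O(\delta)$, where
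\begin{align*}
\Psi(y)=\frac1{h(y)}-\frac y{\rho_0-\bar\sigma^2y}.
\end{align*}
The function $\Psi$ is concave on $[y_1,\rho_0/\bar\sigma^2)$, with $\Psi(y_1)>0=\Psi(\gamma)$. Hence $y=\gamma+O(\delta)$, and \eqref{eq:fp} gives $t_k=\pi_k\lambda_k+O(\delta)$.
\end{proof}

\subsection{The Construction}

The idea is to sample a matrix together with a subspace whose typical vectors look as though they had been planted. This subspace is then rotated onto the span of $\Gamma$.

Draw a standard $m_0\times n$ matrix $A'$ conditioned on $\cG$, and let $\Sigma=\Lambda^{-1/2}Q(A')^{-1}\Lambda^{-1/2}$. Then $2\tau_0I\preceq\Sigma\preceq CI$ for a constant $\tau_0\in(0,1/2)$ that does not depend on $\nu$. Assume that $\nu^2\le\tau_0/2$, and put $\Sigma_0=(\Sigma-\nu^2I)/(1-\nu^2)$, so that $\Sigma_0\succ\tau_0I$. By Lemma~\ref{lem:rmt},
\begin{align}\label{eq:tr0}
\tr_k\Sigma_0=n_k+O_P(\sqrt{n\log n}).
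\end{align}

Draw $F\in\bR^{n\times K}$ with independent $\cN(0,\Sigma_0-\tau_0I)$ columns, and a standard $N\in\bR^{n\times K}$. Let $\Pi_k$ be the projection onto the column space of $F_{[k]}$. Let $O_k$ be a uniformly random $n_k\times K$ matrix whose columns are orthonormal and orthogonal to that space. Define
\begin{align*}
E_k=F_{[k]}+\sqrt{\tau_0}\,\Pi_kN_{[k]},\qquad
\Gamma'_{[k]}=E_k+O_k\big(\Gamma_{[k]}^T\Gamma_{[k]}-E_k^TE_k\big)^{1/2}.
\end{align*}
Since $K=o(n)$, the usual bounds on Gaussian singular values \cite{Ver}, together with \eqref{eq:Gamma}, \eqref{eq:unorm} and \eqref{eq:tr0}, give $\|E_k\|^2\le(1-\tau_0+o(1))n_k$ and $\Gamma_{[k]}^T\Gamma_{[k]}\succeq(1-o(1))n_kI$. The matrix under the square root is therefore positive definite with high probability. If it is not, we use $0$ in place of $E_k$ in the definition of $\Gamma'_{[k]}$.

By construction, $\Gamma'_{[k]}$ and $\Gamma_{[k]}$ have the same Gram matrix. Draw $U$ uniformly among the class rotations with $U\Gamma'=\Gamma$. With $\Delta=\mathrm{diag}(d_i)\Lambda^{-1/2}\preceq I$ and a fresh standard matrix $N'$, the output is
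\begin{align}\label{eq:Hhat}
\hat H=A'U^T\Delta+N'(I-\Delta^2)^{1/2}.
\end{align}

\subsection{The Law of the Rotated Vector}

Let $g'=\Gamma'\theta$ and $p=U^Tu$. We show that $p$ is close to a sample from $\cN(0,\Sigma)$.

We have $g'_{[k]}=E_k\theta+r_ko_k$ with high probability, where $r_k\ge0$. Here $o_k$ is uniform on the unit sphere of the kernel of $\Pi_k$, given $(\cH,\Gamma,A',F,N)$. Let $\chi_k^2$ be a fresh chi-squared variable with $n_k-K$ degrees of freedom, and set $\tilde g_{[k]}=E_k\theta+\sqrt{\tau_0}\chi_ko_k$. The vectors $\Pi_kN_{[k]}\theta+\chi_ko_k$ are standard and independent of $F$. Hence $\tilde g\sim\cN(0,\Sigma_0)$ given $(\cH,\Gamma,A')$. By \eqref{eq:unorm} and \eqref{eq:tr0},
\begin{align*}
r_k^2-\tau_0\chi_k^2=\|g_{[k]}\|^2-\|\tilde g_{[k]}\|^2=O_P(\sqrt{n\log n}).
\end{align*}
Since $\chi_k$ is of order $\sqrt n$, this gives $\|g'-\tilde g\|^2=O_P(\log n)$.

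Given $(\cH,g)$, the law of $\Gamma$ in \eqref{eq:Gamma} is invariant under class rotations that fix $g$. Such a rotation leaves $A'$, $\Gamma'$ and $\tilde g$ unchanged, and it multiplies $U$ on the left. Given $(\cH,g,A',\Gamma',\tilde g)$, the matrix $U$ is therefore uniform among the class rotations with $Ug'=g$.

Decompose $u_{[k]}=a_kg_{[k]}+u_k^\perp$, with $u_k^\perp$ orthogonal to $g_{[k]}$. Then $p_{[k]}=a_kg'_{[k]}+\|u_k^\perp\|o_k'$, where $o_k'$ is a uniform unit vector orthogonal to $g'_{[k]}$. By \eqref{eq:Gamma} and \eqref{eq:unorm},
\begin{align*}
a_k=\sqrt{1-\nu^2}+O_P(n^{-1/2}),\qquad\|u_k^\perp\|=\nu\sqrt{n_k}+O_P(1).
\end{align*}
Multiplying each $o_k'$ by a fresh chi variable, and adding a fresh Gaussian component along $g'_{[k]}$, gives a standard vector $\xi'$. This vector is independent of the conditioning variables and satisfies $\|\xi'_{[k]}-\sqrt{n_k}o_k'\|=O_P(1)$. Consequently $\tilde p=\sqrt{1-\nu^2}\,\tilde g+\nu\xi'$ satisfies
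\begin{align}\label{eq:ptilde}
\tilde p\sim\cN(0,\Sigma)\ \text{ given }(\cH,A'),\qquad\|p-\tilde p\|^2=O_P(\log n).
\end{align}

\subsection{The Law of the Output}

Given $\cH$ alone, the law of $\Gamma$ is invariant under class rotations that fix $u$. Such a rotation leaves $A'$, $p$ and $\tilde p$ unchanged, and it multiplies $U$ on the left. Given $(\cH,A',p,\tilde p)$, the matrix $U$ is thus uniform among the class rotations with $Up=u$.

Let $R$ be the class rotation that turns the direction of each $\tilde p_{[k]}$ into that of $p_{[k]}$ within their common plane. By \eqref{eq:ptilde}, $\|R-I\|_F^2=O_P(\log n/n)$. Hence $\tilde A=A'(UR)^T$ satisfies
\begin{align}\label{eq:Atilde}
\|\tilde A-A'U^T\|_F^2=O_P(\log n).
\end{align}
Define $\tilde u$ by $\tilde u_{[k]}=u_{[k]}\|\tilde p_{[k]}\|/\|u_{[k]}\|$, so that $\|\tilde u-u\|^2=O_P(\log n)$. The matrix $UR$ is uniform among the class rotations that map $\tilde p$ to $\tilde u$. In particular, it is independent of $A'$ given $(\cH,\tilde p)$.

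By \eqref{eq:ptilde} and Bayes' rule, the law of $A'$ given $(\cH,\tilde p)$ has density proportional to
\begin{align*}
f(A)=\one(A\in\cG)\,\det Q(A)^{1/2}
\end{align*}
with respect to $\bar\sH(\Lambda^{1/2}\tilde p)$. The function $f$ is invariant under class rotations. The conditional law of $\tilde A$ therefore has density proportional to $f$ with respect to $\mu=\bar\sH(\Lambda^{1/2}\tilde u)$.

This tilt is negligible. For $A_1,A_2\in\cG$,
\begin{align*}
|\log\det Q(A_1)-\log\det Q(A_2)|\le c_1^{-1}\sqrt n\,\|Q(A_1)-Q(A_2)\|_F\le C\|A_1-A_2\|_F .
\end{align*}
Extend $\frac12\log\det Q$ from $\cG$ to a $C$-Lipschitz function on all matrices. The measure $\mu$ is Gaussian with covariance at most $I$, so this function is sub-Gaussian about its mean with a bounded parameter. By Lemma~\ref{lem:rmt}(b), $\mu(\cG)\ge1/2$ with high probability. It follows that $\int f^2d\mu\le C(\int fd\mu)^2$, and the tilted law has bounded relative entropy with respect to $\mu$.

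For such a Gaussian measure, Talagrand's inequality \cite{Tal} bounds the squared quadratic Wasserstein distance by twice the relative entropy. Thus $\tilde A$ can be coupled, at distance $O_P(1)$, to a matrix with conditional law $\mu$.

Substitute this matrix for $A'U^T$ in \eqref{eq:Hhat}. By \eqref{eq:Atilde}, the result is within squared distance $O_P(\log n)$ of $\hat H$. Given $(\cH,\tilde p)$, its rows are independent and Gaussian with covariance
\begin{align*}
I-\frac{\tilde v\tilde v^T}{\|\Lambda^{1/2}\tilde u\|^2+n\bar\sigma^2},\qquad\tilde v=\mathrm{diag}(d_i)\,\tilde u .
\end{align*}
Here $\|\tilde v-v\|^2=O_P(\log n)$. By \eqref{eq:bins} and \eqref{eq:unorm}, the denominator equals $n/\beta+O_P(\sqrt{n\log n})$, and so does $nq(v)$. This covariance is therefore within Frobenius distance $O_P(\sqrt{\log n/n})$ of $\sC(v)$. Both matrices are bounded below with high probability, so the same estimate holds for their square roots. Applying the two square roots to a common standard matrix with $m_0$ rows produces the required matrix $H$. This proves Proposition~\ref{prop:hom}.

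\section{Proof of Proposition~\ref{prop:back}}\label{app:back}

We say that a matrix has a given law {\em up to left rotation} if its Gram matrix has the corresponding law. For a left-invariant target law, multiplying such a matrix on the left by an independent Haar orthogonal matrix produces that law exactly.

\subsection{One Step of the Recursion}

\begin{lemma}\label{lem:peel}
Let $a$ be a unit vector, and put $P_a=I-aa^T$, $z'=P_az$ and $s=\ip az/\sqrt{nq(z)}$. Let $\chi^2$ be chi-squared with $r$ degrees of freedom, let $N$ be standard and let $H'\sim\sH_{r-1}(z')$, all independent. Then the matrix with first row
\begin{align}\label{eq:row}
\chi\Big(\sqrt{1-s^2}\,a-\frac{s\,z'}{\sqrt{nq(z')}}\Big)-P_a\sC(z')^{1/2}N
\end{align}
and remaining rows $H'P_a$ has law $\sH_r(z)$ up to left rotation.
\end{lemma}
\begin{proof}
Let $w\sim\cN(0,\sC(z))$. Then $\ip wa$ has variance $1-s^2=q(z')/q(z)$. Given $\ip wa$, the vector $P_aw$ is Gaussian with mean $-\ip wa\ip az\,z'/(nq(z'))$ and covariance $P_a\sC(z')P_a$. For $H\sim\sH_r(z)$, condition on $Ha$ and rotate the rows so that this vector becomes $\chi\sqrt{1-s^2}\,\mathbf e_1$. The conditionally centered parts of the rows remain independent with the same covariance.
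\end{proof}

The same argument, conditioning on the samples, shows that the augmented matrix $[\,Az/\sqrt n+\sigma_0W,\ A\,]$ with $m_0$ rows has, up to left rotation, the law of
\begin{align}\label{eq:top}
\begin{bmatrix}\chi\sqrt{q(z)}&\big(\chi z/\sqrt{nq(z)}+\sC(z)^{1/2}N\big)^T\\0&H'\end{bmatrix},
\end{align}
where $\chi^2$ has $m_0$ degrees of freedom and $H'\sim\sH_{m_0-1}(z)$.

\subsection{The Construction}

For $0\le t\le T$, let $\bar z_t=\tilde x-M_t$, $\bar q_t=e_t+\sigma_0^2$ and $\mu_t=\sqrt{\gamma_{t+1}-\gamma_t}$. From $\cZ$, the reduction can compute
\begin{align*}
\zeta_t=\frac{Z(\gamma_{t+1})-Z(\gamma_t)}{\mu_t}-\mu_tM_t=\mu_t\bar z_t+N_t ,
\end{align*}
where $N_0,\dots,N_T$ are standard and independent of each other and of $(x,\tilde x)$. For $1\le t\le T$, let $a_t$ be the unit vector in the direction of $M_t-M_{t-1}$, and put $P_t=I-a_ta_t^T$ and $\bar s_t=\sqrt{(e_{t-1}-e_t)/\bar q_{t-1}}$. The recursion \eqref{eq:se} says precisely that
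\begin{align}\label{eq:match}
\mu_0^2=\rho_0/\bar q_0,\qquad\mu_t^2=\rho_0\bar s_t^2/\bar q_t\quad(t\ge1).
\end{align}

Let $\hat H_T$ consist of the first $m_0-T-1$ rows of $\hat H$. For $t=T,\dots,1$, define $\hat H_{t-1}$, and finally $(\hat y,\hat A)$, by
\begin{align}\label{eq:build}
\hat H_{t-1}=\begin{bmatrix}\big(\sqrt{m_0(1-\bar s_t^2)}\,a_t-P_t\zeta_t\big)^T\\\hat H_tP_t\end{bmatrix},
\qquad
[\,\hat y,\ \hat A\,]=O\begin{bmatrix}\sqrt{m_0\bar q_0}&\zeta_0^T\\0&\hat H_0\end{bmatrix},
\end{align}
where $O$ is a fresh Haar orthogonal matrix.

For comparison we build an exact instance, using quantities that the reduction does not know. Starting from $z_0=\bar z_0$, let
\begin{align*}
z_t=P_tz_{t-1},\qquad q_t=q(z_t),\qquad s_t=\ip{a_t}{z_{t-1}}/\sqrt{nq_{t-1}} .
\end{align*}
Let $H_T$ consist of the first $m_0-T-1$ rows of $H\sC(v)^{-1/2}\sC(z_T)^{1/2}$. Obtain $H_{t-1}$ from $H_t$ as in Lemma~\ref{lem:peel}, using $a_t$, $N_t$ and a fresh $\chi_t$ with $m_0-t$ degrees of freedom. Finally form \eqref{eq:top} from $z_0$, $N_0$ and $H_0$, and multiply by $O$ to get $[\,y_0,\ A_0\,]$.

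Let $\mathcal F_t$ be generated by $(x,\tilde x,N_0,\dots,N_{t-1})$. The vectors $a_t$ and $z_t$ are $\mathcal F_t$-measurable. We claim that, given $\mathcal F_{t+1}$, the matrix $H_t$ has law $\sH_{m_0-t-1}(z_t)$ up to left rotation. For $t=T$ this follows from Proposition~\ref{prop:hom}. If it holds for $t$, then the Gram matrix of $H_t$ is independent of $N_t$ given $\mathcal F_t$, and Lemma~\ref{lem:peel} proves the claim for $t-1$. By \eqref{eq:top}, the pair $(y_0,A_0)$ therefore has the required law given $(x,\tilde x)$.

\subsection{Bounding the Error}

Let $w_t=z_t-\bar z_t$, $b_t=\ip{a_t}{\bar z_t}$ and $f_t=\ip{a_t}{w_{t-1}}$. Since $z_{t-1}=\bar z_t+(M_t-M_{t-1})+w_{t-1}$, we have
\begin{align*}
w_t=P_tw_{t-1}-b_ta_t,\qquad\ip{a_t}{z_{t-1}}=\|M_t-M_{t-1}\|+b_t+f_t .
\end{align*}
Given the observations up to time $\gamma_t$, the vector $a_t$ is fixed, and $\bar z_t$ has independent centered entries of bounded variance. Thus $\bE b_t^2\le C$. Summing the identity $\|w_t\|^2=\|w_{t-1}\|^2-f_t^2+b_t^2$ gives
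\begin{align}\label{eq:w}
\max_t\bE\|w_t\|^2+\sum_t\bE f_t^2\le CT .
\end{align}

Next, $dM=Vd\hat{\mathsf B}$ and $V$ is bounded. By the Burkholder-Davis-Gundy inequality, each entry of $M_t-M_{t-1}$ has fourth moment at most $C(e_{t-1}-e_t)$. Its second moment is $e_{t-1}-e_t$. Hence
\begin{align*}
\bE\Big(\|M_t-M_{t-1}\|-\sqrt{n(e_{t-1}-e_t)}\Big)^2\le\frac{\mathrm{Var}\,\|M_t-M_{t-1}\|^2}{n(e_{t-1}-e_t)}\le C .
\end{align*}
Similarly, \eqref{eq:regular} gives $\bE(\|\bar z_t\|-\sqrt{ne_t})^2\le C$. We combine these bounds with \eqref{eq:w}, and use $q_t\ge\sigma_0^2$ and $\sum_t\bar s_t^2\le C$, to obtain
\begin{align}\label{eq:scalars}
n\,\bE\big(\sqrt{q_t}-\sqrt{\bar q_t}\big)^2\le CT,\qquad n\sum_t\bE(s_t-\bar s_t)^2\le CT .
\end{align}

We now compare the exact row \eqref{eq:row} with the row added at step $t$ of \eqref{eq:build}. We use \eqref{eq:match}, the bounds $\|z_t\|^2\le nq_t$ and $1-\bar s_t^2\ge\sigma_0^2/\bar q_0$, and the identity $z_t-P_t\bar z_t=P_tw_t$. The distance between the two rows is at most
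\begin{align*}
|\chi_t-\sqrt{m_0}|+C\sqrt n\,|s_t-\bar s_t|+C\bar s_t\Big(1+\|w_t\|+\sqrt n\,\big|\sqrt{q_t}-\sqrt{\bar q_t}\big|\Big)+\big\|(I-\sC(z_t)^{1/2})N_t\big\| .
\end{align*}
The first term has bounded second moment. So does the last, because $I-\sC(z_t)^{1/2}$ has rank one, has norm at most one, and is independent of $N_t$. By \eqref{eq:w}, \eqref{eq:scalars} and $\sum_t\bar s_t^2\le C$, the expected squared distances sum to at most $CT$. In the same way, the top rows of \eqref{eq:top} and of the last matrix in \eqref{eq:build} are at distance $O_P(1)$.

It remains to compare $H_T$ with $\hat H_T$. The formula
\begin{align*}
\sC(z)^{1/2}=I-\frac{zz^T}{n\big(q(z)+\sigma_0\sqrt{q(z)}\big)}
\end{align*}
shows that $\|\sC(z)^{1/2}-\sC(z')^{1/2}\|_F\le C\|z-z'\|/\sqrt n$. Moreover, $\bE\|z_T-v\|^2\le2\bE\|w_T\|^2+2n(e_T-e_\infty)\le CT$. Together with Proposition~\ref{prop:hom}, this gives $\|H_T-\hat H_T\|_F^2=O_P(\log n)$.

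Errors in different rows add in squares, and the projections $P_t$ do not increase them. Since $T=O(\log n)$, we obtain \eqref{eq:close}. This proves Proposition~\ref{prop:back}.

\section{Proof of Proposition~\ref{prop:ld}}\label{app:ld}

We follow the low-degree calculation of \cite{MaoWein}. Given $\theta$, the likelihood ratio of one block is $h(G_i\theta)$, where $h$ is the density of $\tilde s=\sqrt{1-\nu^2}\,s_1+\nu P\xi_1$ with respect to the standard Gaussian law on $\one^\perp$. Let $h=\sum_dh_d$ be its Hermite expansion. Since $\tilde s$ has mean zero and covariance $P$, we have $h_1=h_2=0$. With an independent standard $\xi'$,
\begin{align*}
\|h_d\|^2=\frac{\big\|\bE(\tilde s+\mathrm{i}P\xi')^{\otimes d}\big\|^2}{d!}\le\frac{(C(B+d))^d}{d!}\le(C'B)^d .
\end{align*}

Let $\theta'$ be an independent copy of $\theta$. The degree-$d$ component of the full likelihood ratio has squared norm equal to $\bE\ip\theta{\theta'}^d$ times the coefficient of $t^d$ in $(\sum_j\|h_j\|^2t^j)^{2n}$. At most $d/3$ blocks contribute to each term of this coefficient, and there are at most $2^d$ ways to divide the degree among them. Since $\bE\ip\theta{\theta'}^d\le(d/K)^{d/2}$, the squared norm is at most
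\begin{align*}
\Big(\frac dK\Big)^{d/2}(2C'B)^d\Big(\frac{6en}d\Big)^{d/3}\le\Big(\frac{CB^6n^2d}{K^3}\Big)^{d/6}.
\end{align*}
For $d_n=o(n/B^{18})$, the sum of these bounds over $3\le d\le d_n$ tends to zero. The proposition follows from the Cauchy-Schwarz inequality.

\begin{thebibliography}{99}

\bibitem{RG} G.~Reeves and M.~Gastpar, ``The sampling rate-distortion tradeoff for sparsity pattern recovery in compressed sensing,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, no.~5, 2012.

\bibitem{DMM} D.~L. Donoho, A.~Maleki, and A.~Montanari, ``Message-passing algorithms for compressed sensing,'' \emph{Proc. Nat. Acad. Sci.}, vol.~106, 2009.

\bibitem{BM} M.~Bayati and A.~Montanari, ``The dynamics of message passing on dense graphs, with applications to compressed sensing,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~2, 2011.

\bibitem{RP} G.~Reeves and H.~D. Pfister, ``The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, no.~4, 2019.

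\bibitem{BMDK} J.~Barbier, N.~Macris, M.~Dia, and F.~Krzakala, ``Mutual information and optimality of approximate message-passing in random linear estimation,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, no.~7, 2020.

\bibitem{BKMMZ} J.~Barbier, F.~Krzakala, N.~Macris, L.~Miolane, and L.~Zdeborov\'a, ``Optimal errors and phase transitions in high-dimensional generalized linear models,'' \emph{Proc. Nat. Acad. Sci.}, vol.~116, 2019.

\bibitem{KMSSZ} F.~Krzakala, M.~M\'ezard, F.~Sausset, Y.~Sun, and L.~Zdeborov\'a, ``Statistical-physics-based reconstruction in compressed sensing,'' \emph{Phys. Rev. X}, vol.~2, 2012.

\bibitem{CM} M.~Celentano and A.~Montanari, ``Fundamental barriers to high-dimensional regression with convex penalties,'' \emph{Ann. Statist.}, vol.~50, no.~1, 2022.

\bibitem{CMW} M.~Celentano, A.~Montanari, and Y.~Wu, ``The estimation error of general first order methods,'' in \emph{Proc. Conf. Learning Theory}, 2020.

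\bibitem{GZ} D.~Gamarnik and I.~Zadik, ``Sparse high-dimensional linear regression. Estimating squared error and a phase transition,'' \emph{Ann. Statist.}, vol.~50, no.~2, 2022.

\bibitem{FP} A.~S. Bandeira, A.~El~Alaoui, S.~B. Hopkins, T.~Schramm, A.~S. Wein, and I.~Zadik, ``The Franz-Parisi criterion and computational trade-offs in high dimensional statistics,'' in \emph{Proc. NeurIPS}, 2022.

\bibitem{MW} A.~Montanari and A.~S. Wein, ``Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation,'' arXiv:2212.06996.

\bibitem{Li} Z.~Li, ``Almost sharp equivalence between approximate message passing and low-degree polynomials,'' arXiv:2609.06988.

\bibitem{FJSW} D.~Fu, C.~Jones, Y.~Sohn, and A.~S. Wein, ``Degree-$o(n)$ optimality of approximate message passing,'' arXiv:2611.35830.

\bibitem{BDT} R.-D. Buhai, J.~Ding, and S.~Tiegel, ``Computational-statistical gaps for improper learning in sparse linear regression,'' in \emph{Proc. Conf. Learning Theory}, 2024.

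\bibitem{KKMR} J.~Kelner, F.~Koehler, R.~Meka, and D.~Rohatgi, ``Lasso with latents: Efficient estimation, covariate rescaling, and computational-statistical gaps,'' in \emph{Proc. Conf. Learning Theory}, 2024.

\bibitem{GVV} A.~Gupte, N.~Vafa, and V.~Vaikuntanathan, ``Sparse linear regression and lattice problems,'' arXiv:2402.14645.

\bibitem{DH} L.~Demanet and P.~Hand, ``Scaling law for recovering the sparsest element in a subspace,'' \emph{Inf. Inference}, vol.~3, no.~4, 2014.

\bibitem{HSSS} S.~B. Hopkins, T.~Schramm, J.~Shi, and D.~Steurer, ``Fast spectral algorithms from sum-of-squares proofs: Tensor decomposition and planted sparse vectors,'' in \emph{Proc. ACM Symp. Theory of Computing}, 2016.

\bibitem{MaoWein} C.~Mao and A.~S. Wein, ``Optimal spectral recovery of a planted vector in a subspace,'' arXiv:2105.15081.

\bibitem{BKW} A.~S. Bandeira, D.~Kunisky, and A.~S. Wein, ``Computational hardness of certifying bounds on constrained PCA problems,'' arXiv:1902.07324.

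\bibitem{BB} M.~Brennan and G.~Bresler, ``Reducibility and statistical-computational gaps from secret leakage,'' in \emph{Proc. Conf. Learning Theory}, 2020.

\bibitem{Bolt} E.~Bolthausen, ``An iterative construction of solutions of the TAP equations for the Sherrington-Kirkpatrick model,'' \emph{Comm. Math. Phys.}, vol.~325, 2014.

\bibitem{ZSWB} I.~Zadik, M.~J. Song, A.~S. Wein, and J.~Bruna, ``Lattice-based methods surpass sum-of-squares in clustering,'' in \emph{Proc. Conf. Learning Theory}, 2022.

\bibitem{DJM} D.~L. Donoho, A.~Javanmard, and A.~Montanari, ``Information-theoretically optimal compressed sensing via spatial coupling and approximate message passing,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, no.~11, 2013.

\bibitem{GZlll} D.~Gamarnik and I.~Zadik, ``High dimensional linear regression using lattice basis reduction,'' in \emph{Proc. NeurIPS}, 2018.

\bibitem{LS} R.~S. Liptser and A.~N. Shiryaev, \emph{Statistics of Random Processes I}, 2nd~ed. Springer, 2001.

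\bibitem{GWSV} D.~Guo, Y.~Wu, S.~Shamai, and S.~Verd\'u, ``Estimation in Gaussian noise: Properties of the minimum mean-square error,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~4, 2011.

\bibitem{WW} B.~Wang and R.~Wang, ``The complete mixability and convex minimization problems with monotone marginal densities,'' \emph{J. Multivariate Anal.}, vol.~102, 2011.

\bibitem{TOH} C.~Thrampoulidis, S.~Oymak, and B.~Hassibi, ``Regularized linear regression: A precise analysis of the estimation error,'' in \emph{Proc. Conf. Learning Theory}, 2015.

\bibitem{SB} J.~W. Silverstein and Z.~D. Bai, ``On the empirical distribution of eigenvalues of a class of large dimensional random matrices,'' \emph{J. Multivariate Anal.}, vol.~54, 1995.

\bibitem{Ver} R.~Vershynin, \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{Tal} M.~Talagrand, ``Transportation cost for Gaussian and other product measures,'' \emph{Geom. Funct. Anal.}, vol.~6, 1996.

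\end{thebibliography}
\end{document}
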